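\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\title{Top cohomology groups of the spaces of nonsingular curves of degree $d\ge 6$ in ${\bf CP}^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\C}{{\bf C}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\CP}{{\bf CP}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dlog}{dlog}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\begin{document}
\maketitle

\section{Main results}

Let $\Pi_d$ be the vector space of complex ternary forms of degree $d\ge3$, let $P_d\subset\Pi_d$ be the set of nonsingular forms, and let $M_d=P_d/GL_3(\C)$ be the moduli space of nonsingular plane curves. This is an affine variety of dimension
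$$m=\binom{d+2}{2}-9,$$
so $H^i(M_d)=0$ for $i>m$. (All cohomology groups have rational coefficients.) Peters and Steenbrink \cite{PS} proved that there is an isomorphism of mixed Hodge structures
\begin{equation}\label{ps}
H^*(P_d)\cong H^*(GL_3(\C))\otimes H^*(M_d).
\end{equation}
The space $M_d$ has the cohomology of a point for $d=3$ (Vassiliev \cite{Va}) and for $d=5$ (Gorinov \cite{Go}). For $d=4$ its Poincar\'e polynomial is $1+t^6$ \cite{Lo,Va}. We show that the quintics are the last case in which the cohomology is trivial.

\begin{theorem}\label{one}
For every $d\ge6$ the group $H^m(M_d)$ is nonzero, and it has $\Q(-m)$ as a subquotient. In particular, the Poincar\'e polynomial of $P_d$ equals $(1+t)(1+t^3)(1+t^5)$ only for $d=3$ and $d=5$.
\end{theorem}

In higher degrees this group is very large and is not of Tate type.

\begin{theorem}\label{two}
Let $d\ge16$, and let $e$ be the largest even integer such that $3e+4\le d$. There is an elliptic curve $\mathcal E$ such that $H^m(M_d)$ has a subquotient isomorphic to the direct sum of
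$$\prod_{j=0}^{e-1}\binom{e-1}{j}$$
copies of the Hodge structure $H^1(\mathcal E)(1-m)$.
\end{theorem}

Together with an elementary upper bound, this shows that the cohomology of $M_d$ grows exponentially with its dimension.

\begin{corollary}\label{growth}
We have
$$\exp\Bigl(\frac{d^2}{18}-O(d\log d)\Bigr)\le\dim H^m(M_d)\le\sum_i\dim H^i(M_d)\le\exp(58d^2).$$
\end{corollary}

\begin{corollary}\label{count}
For $d\ge16$ the number of nonsingular plane curves of degree $d$ over ${\bf F}_q$ is not a polynomial in $q$, even if finitely many characteristics are excluded.
\end{corollary}

Since \cite{Va,Go}, the work on general $d$ has concerned mostly the stable range. Tommasi \cite{To} proved that $H^i(M_d)=0$ for $0<i<(d+1)/2$; see \cite{Au} for other ambient varieties. The earlier result closest to ours is due to Banerjee \cite{Ba}. For large $d\equiv1\pmod4$ he expressed the leading unstable term of the class of $P_d$ in the Grothendieck ring through the cohomology of a local system on $\mathcal M_{1,1}$. That term accounts for $O(d)$ classes. As far as we know, it has been open whether $H^m(M_d)\ne0$ for any $d\ge6$, and no superpolynomial lower bound for the Betti numbers was available. For comparison, the top-weight cohomology of the moduli space of all curves of genus $g$ grows at least exponentially in $g$ \cite{CGP}. We do not determine $H^*(M_d)$ completely, and we do not treat hypersurfaces of higher dimension.

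The proofs do not use a classification of singular sets. We construct logarithmic $m$-forms on $M_d$ with prescribed residues along the locus of curves that contain many lines. Such forms exist because Cayley's undulation invariant vanishes along this locus to a higher order, relative to its degree, than the discriminant does. Section \ref{method} describes the general method, and in Section \ref{prelim} we compare the two invariants. The theorems and corollaries are proved in Section \ref{curves}.

\section{The method of residues}\label{method}

Let $K$ be a finitely generated extension of $\C$ of transcendence degree $n$. By a {\it form of $K$} we mean a rational differential form of degree $n$. By a {\it divisor of $K$} we mean a divisorial valuation $v$; its residue field is denoted by $K(v)$. A form $\omega$ is {\it logarithmic} if $\ord_v\omega\ge-1$ for all divisors $v$, and then $v$ is a {\it pole} of $\omega$ if $\ord_v\omega=-1$. We use the following standard facts.

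\begin{enumerate}
\item[(a)] Let $W$ be a smooth projective model of $K$ and $D\subset W$ a reduced divisor with simple normal crossings. Every section of $\Omega^n_W(D)$ is logarithmic. Each of its poles is a monomial valuation in the equations of some components of $D$, centred at a component of their intersection \cite[Proposition 5.1]{JM}.

\item[(b)] If $v'$ lies over $v$ in a finite extension of $K$ and has ramification index $k$, then $\ord_{v'}\omega+1=k(\ord_v\omega+1)$. So being logarithmic and being a pole can be checked in a finite extension.

\item[(c)] Let $H^i(K)$ be the direct limit of the mixed Hodge structures $H^i(W')$ over the nonempty Zariski open subsets $W'\subset W$. Logarithmic forms inject into $H^n(K)\otimes\C$ \cite{De}. The pull-back and the trace for a finite extension, and the residue $H^n(K)\to H^{n-1}(K(v))(-1)$, are morphisms of mixed Hodge structures. On logarithmic forms they agree, up to constants, with the usual operations.
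\end{enumerate}

Suppose that $K$ is a finite extension of the function field of a normal projective variety $X$, and let $A$ be a $\Q$-Cartier $\Q$-divisor on $X$. For a valuation $w$ of $K$ we denote by $w(A)$ the value of $w$ on a local equation of $A$ at the centre of $w$.

\begin{definition}
A form is $A$-admissible if it is logarithmic and $w(A)>0$ for each of its poles $w$.
\end{definition}

If $v$ is a divisor of $K$ with $v(A)=0$, the pull-back of $A$ to a smooth model can be restricted to the prime divisor corresponding to $v$. So we can also speak of $A$-admissible forms of $K(v)$.

The next statement is a version of the usual way of lifting sections from log canonical centres.

\begin{theorem}\label{lift}
Let $A$ be an ample and $B$ an effective $\Q$-Cartier $\Q$-divisor on $X$. Let $v_1,\ldots,v_k$ be distinct divisors of $K$ such that $v_i(A)=0$ and $v_i(B)>0$. For each $i$ let $\sigma_i$ be an $A$-admissible form of $K(v_i)$, possibly zero. Then there is an $(A+B)$-admissible form of $K$ whose residue at $v_i$ is $\sigma_i$ for every $i$.
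\end{theorem}

{\it Proof.} Choose a smooth projective model $\pi:W\to X$ of $K$ on which the $v_i$ are disjoint prime divisors $E_i$, and on which the supports of $\pi^*A$ and $\pi^*B$ together have simple normal crossings. Put $E=\sum E_i$. Let $D$ be the reduced sum of the components that have a positive coefficient in $\pi^*A$.

The divisor $\pi^*A$ is nef and big, and $D=\lceil\eps\pi^*A\rceil$ for small rational $\eps>0$. By the Kawamata--Viehweg theorem \cite[\S 9.1.C]{La} we have $H^1(W,\Omega^n_W(D))=0$. Hence the residue map
$$H^0(W,\Omega^n_W(D+E))\to\bigoplus_iH^0(E_i,\Omega^{n-1}_{E_i}(D|_{E_i}))$$
is surjective. Since $\sigma_i$ is $A$-admissible, it belongs to the $i$-th summand on the right. Let $\omega$ be a preimage of $(\sigma_i)$.

Every component of $D+E$ has a positive coefficient in $\pi^*(A+B)$. By (a), a pole $w$ of $\omega$ is centred at a stratum of $D+E$, and no other component of $\pi^*(A+B)$ contains this stratum. So $w(A+B)>0$. $\diamondsuit$

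\section{Preliminaries on two invariants}\label{prelim}

We write $\doteq$ for equality up to a nonzero constant factor. An $SL_2$-invariant $F$ of several binary forms gives an $SL_3$-invariant $F_\ell$ of a linear form $\ell$ and several ternary forms: restrict the latter to the plane $\ell=0$, with the area form determined by $\ell$. If $F$ has degree $k_i$ in a form of degree $d_i$, then $F_\ell$ is a polynomial of degree $\frac12\sum k_id_i$ in $\ell$. This applies in particular to the resultant $\Res$ and the discriminant $\Disc$.

The first invariant is the discriminant $\Delta$ of ternary forms, of degree $3(d-1)^2$. Recall that if $f$ defines a nodal curve, the values $h(x)$ at its nodes $x$ are independent linear functions of $h\in\Pi_d$. Near $f$, the hypersurface $\Delta=0$ consists of smooth branches tangent to the hyperplanes $h(x)=0$.

To define the second invariant, let $d\ge4$ and put
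$$b=4(d-3).$$
The binary forms of degree $d$ with a root of multiplicity $\ge4$ form a cone $\mathcal Q$ of codimension 3 and degree $b$. Consider the irreducible variety
$$I=\{(f,\ell)\in\Pi_d\times\CP^{2\vee}:\ f|_\ell\in\mathcal Q\}.$$
The {\it undulation invariant} $U$ is the equation of the direct image of $I$ in $\Pi_d$. It goes back to Cayley and Salmon, as does the next lemma; see \cite{PSh}.

\begin{lemma}\label{degU}
The degree of $U$ is $6(d-3)(3d-2)$.
\end{lemma}

{\it Proof.} It equals the third Chern number of the bundle on the flag variety formed by the 3-jets of ${\cal O}(d)$ along the line. The Chern roots are $(d-2j)H+jH'$, $0\le j\le3$, where $H^3=H'^3=0$ and $H^2H'=HH'^2=1$. So the degree is $e_3(d-j)-e_3(d-2j)-e_3(j)=18d^2-66d+36$, where $e_3$ is the third elementary symmetric function of the four numbers. $\diamondsuit$
\medskip

Let $\mathrm{Ch}$ be the Chow form of $\mathcal Q$. It has degree $b$ in the Pl\"ucker coordinates of a 3-dimensional space of binary forms. For binary forms $g,h$ of degrees $d-1$ and $d$ in the variables $x,y$, put
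$$\Phi(g,h)=\mathrm{Ch}(h\wedge xg\wedge yg).$$
This invariant has degree $2b$ in $g$ and $b$ in $h$. If $g\ne0$ has no triple root, then $\langle xg,yg\rangle\cap\mathcal Q=0$, and so $\Phi(g,\cdot)\ne0$.

\begin{lemma}\label{vertex}
Let $g=\lambda_1\cdots\lambda_{d-1}$ have simple roots, where $\lambda_j=\det(x_j,\cdot)$, and put $g_j=g/\lambda_j$. Then $\Phi(g,h)$ is a form of degree $b$ in the values $h(x_j)$. Its term containing $h(x_j)^b$ is, up to a nonzero constant,
$$h(x_j)^b\,\Disc(g)^6\,g_j(x_j)^{-4d}.$$
\end{lemma}

{\it Proof.} The $h(x_j)$ are coordinates of $h$ modulo $\langle xg,yg\rangle$. To find the term in question we put $h=qg_j$, with $q$ quadratic. Then
$$\Phi(g,h)=\pm q(x_j)^b\,\mathrm{Ch}(x^2g_j\wedge xyg_j\wedge y^2g_j).$$
The last factor vanishes exactly when $g_j$ has a multiple root, and it has degree $3b=6\deg\Disc(g_j)$. So it is $\doteq\Disc(g_j)^6$. It remains to substitute $q(x_j)=h(x_j)/g_j(x_j)$ and $\Disc(g_j)\doteq\Disc(g)/g_j(x_j)^2$. $\diamondsuit$
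\medskip

If the fibre of $I$ over $f$ is finite, the germ of $U$ at $f$ is a product of local factors, one for each line in the fibre.

\begin{lemma}\label{local}
Let $f=\ell g$, where $g|_\ell$ is nonzero and has no triple root. Then the local factor corresponding to $\ell$, evaluated at $f+th$, is $\gamma t^b\Phi_\ell(g,h)+O(t^{b+1})$, where $\gamma\ne0$ does not depend on $h$.
\end{lemma}

{\it Proof.} Let $\ell=z$, and write the nearby lines as $z=\lambda(x,y)$. Locally $I$ is the preimage of $\mathcal Q$ under the submersion $(h,\lambda)\mapsto(f+h)(x,y,\lambda)$, whose differential at $(0,0)$ is $h|_\ell+\lambda g|_\ell$. So the tangent cone of $I$ is $\{h|_\ell+\lambda g|_\ell\in\mathcal Q\}$. This cone meets the kernel $h=0$ of the projection only at the origin. Hence the tangent cone of the image cycle is the image of this cone, which is the divisor of $\Phi_\ell(g,\cdot)$. $\diamondsuit$
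\medskip

From now on we assume that
\begin{equation}\label{range}
d=r+e\ge6,\qquad\mbox{and either } e=0\ \mbox{ or }\ 4\le e\le(d-4)/3.
\end{equation}
We consider the forms $f=\ell_1\cdots\ell_rC$, where the $\ell_i$ are linear and $C$ has degree $e$. A general such curve has
$$\delta=\binom r2+re=\frac{r(d+e-1)}{2}$$
nodes. Write $[ijk]=\det(\ell_i,\ell_j,\ell_k)$, and put
$$T=\prod_{i<j<k}[ijk],\qquad N=\prod_{i<j}C(\ell_i\times\ell_j),\qquad R=\prod_i\Disc_{\ell_i}(C),$$
$$S=\prod_i\Res_{\ell_i}(C,\Hess C),\qquad\Phi_i=\Phi_{\ell_i}(f/\ell_i,h),$$
$$V(h)=\prod_{i<j}h(\ell_i\times\ell_j)\prod_i\Res_{\ell_i}(C,h).$$
Thus $V(h)$ is the product of the values of $h$ at the nodes. If $e=0$, we put $C=1$ and replace $N,R,S,\Delta(C),U(C)$ by $1$.

\begin{Prop}\label{leading}
We have
\begin{align}
\Delta(f+th)&\doteq t^\delta\,V(h)\,T^3N^3R^2\,\Delta(C)+O(t^{\delta+1}),\label{leadD}\\
U(f+th)&\doteq t^{rb}\,\Phi_1\cdots\Phi_r\,N^{12}S^4\,U(C)+O(t^{rb+1}).\label{leadU}
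\end{align}
\end{Prop}

{\it Proof.} We begin with one line, in any degree $d\ge2$:
\begin{equation}\label{oneline}
\Delta(\ell g+th)\doteq t^{d-1}\Res_\ell(g,h)\Disc_\ell(g)^2\Delta(g)+O(t^d).
\end{equation}
Indeed, the leading coefficient is $\Res_\ell(g,h)$ times a function of $(\ell,g)$, and this function is regular and nonzero when $g$ is nonsingular and transversal to $\ell$. So it is a product of powers of $\Disc_\ell(g)$ and $\Delta(g)$. The degrees in $\ell$ and in $g$ give the exponents. (For $d=2$ both factors are constant.)

In general the leading term of $\Delta(f+th)$ is $t^\delta V(h)u$, where $u$ does not depend on $h$. Put $G_i=\ell_{i+1}\cdots\ell_rC$, and perturb $f$ by $\sum_it_i\ell_1\cdots\ell_{i-1}h_i$, where $t_1\ll t_2\ll\cdots\ll1$. Applying (\ref{oneline}) repeatedly and comparing the coefficients of $\prod t_i^{d-i}$, we get
$$u\prod_i\Res_{\ell_i}(G_i,\ell_1\cdots\ell_{i-1})\doteq\Delta(C)\prod_i\Disc_{\ell_i}(G_i)^2.$$
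The product on the left is $\doteq TN$, and the one on the right is $\doteq T^4N^4R^2$. This proves (\ref{leadD}).

For (\ref{leadU}) we may ignore the subset of codimension $\ge2$ where some $(f/\ell_i)|_{\ell_i}$ is zero or has a triple root. In particular, no four of the lines are concurrent. Suppose that a line other than the $\ell_i$ has contact of order $\ge4$ with $f$ at a point $x$. Then $x\in C$. According as $x$ lies on none, one, or more of the $\ell_i$, we have $U(C)=0$, $S=0$, or $N=0$.

By Lemma \ref{local} the leading term of $U(f+th)$ is therefore $t^{rb}\Phi_1\cdots\Phi_r\,u$, where $u$ does not depend on $h$ and is regular and nonzero wherever $NS\,U(C)\neq0$. The zero sets of $U(C)$ and of each factor of $N$ and $S$ are irreducible, being images of irreducible incidence varieties. Also, $u$ is symmetric in the lines. So $u\doteq N^\alpha S^\beta U(C)^\gamma$ with rational exponents.

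At a general point of $U(C)=0$ the undulation point of $C$ lies on none of the lines. Near that point the contact conditions for $f$ and for $C$ define the same scheme, and hence $\gamma=1$. To find $\alpha$ and $\beta$ we use the following degrees:
$$\begin{array}{c|ccc}
&N&S&\Phi_1\cdots\Phi_r\\\hline
\mbox{in }\ell_i&(r-1)e&3e(e-2)&2b(r-1)+b(3d-2)/2\\
\mbox{in }C&r(r-1)/2&6r(e-1)&2br
\end{array}$$
The whole coefficient of $t^{rb}$ has degree $\deg U-rb$ in each $\ell_i$ and in $C$. By Lemma \ref{degU} this gives
\begin{align*}
\alpha(r-1)e+3\beta e(e-2)&=12(d-3)e,\\
\alpha r(r-1)/2+6\beta r(e-1)+6(e-3)(3e-2)&=6(d-3)(d+2e-2).
\end{align*}
For $e\ge4$ the unique solution is $\alpha=12$, $\beta=4$. For $e=0$ the function $u$ is constant. $\diamondsuit$
\medskip

We now put
$$c=\frac{\delta}{rb}=\frac{d+e-1}{8(d-3)},\qquad a=\frac{3(d-3e-3)}{2(d-3)},\qquad a'=2+\frac d{d-3}-6c,$$
$$s=\deg\Delta-c\deg U=\frac34\bigl(d(d-3e-3)+2e+2\bigr).$$
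By (\ref{range}) both $a$ and $s$ are positive. Consider the formal product
\begin{equation}\label{psi}
\Psi=(TN)^a\,R^{a'}\,\Delta(C)\,S^{-4c}\,U(C)^{-c}.
\end{equation}
An identity with rational exponents is understood to hold after both sides are raised to a suitable power.

For a node $x\in\ell_i$, let $\Phi_{i,x}$ be the term of $\Phi_i$ that contains $h(x)^b$. Put $\theta_x=1/2$ if $x$ lies on two of the lines, and $\theta_x=1$ if $x\in C$.

\begin{Prop}\label{ratio}
We have
$$\lim_{t\to0}\frac{\Delta(f+th)}{U(f+th)^c}\doteq\Psi\cdot\prod_{i=1}^r\prod_{x\in\ell_i}\Bigl(\frac{\Phi_{i,x}}{\Phi_i}\Bigr)^{\theta_x/b}.$$
In particular, $\Psi$ has degree $s$ in each $\ell_i$ and, if $e>0$, in $C$.
\end{Prop}

{\it Proof.} Apply Lemma \ref{vertex} to $g=(f/\ell_i)|_{\ell_i}$, and take the product over all $i$ and $x\in\ell_i$ with the exponents $\theta_x/b$. The values of $h$ give $V(h)$. On each line $\sum_x\theta_x/b=c$, and $\prod_i\Disc_{\ell_i}(f/\ell_i)\doteq T^6N^4R$. In the product of the factors $g_j(x_j)^{\theta_{x_j}}$, two nodes $x,y$ on one line contribute their determinant to the power $\theta_x+\theta_y$. So this product is $\doteq T^3N^3R$. Hence
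$$\prod_{i,x}\Phi_{i,x}^{\theta_x/b}\doteq V(h)\,(T^6N^4R)^{6c}\,(T^3N^3R)^{-d/(d-3)}.$$
Now use Proposition \ref{leading}. Both $T$ and $N$ get the exponent $3+\frac{3d}{d-3}-36c=a$, and $R$ gets the exponent $a'$. $\diamondsuit$

\section{Logarithmic forms for plane curves}\label{curves}

Let $\overline M$ be the GIT quotient of ${\bf P}(\Pi_d)$ by $SL_3$. Let $Y$ be the GIT quotient of $(\CP^{2\vee})^r\times{\bf P}(\Pi_e)$ with respect to ${\cal O}(1,\ldots,1)$. Multiplication of forms gives a finite map $Y\to\overline M$. An invariant that has the same positive degree in all its arguments defines an ample $\Q$-Cartier divisor on the quotient, whose class is proportional to the degree. In particular, $\dv\Psi$ is an ample $\Q$-divisor on $Y$.

Nodal curves of degree $\ge4$ are stable, and $r\ge6$ general lines have no projective symmetries. So $\overline M$ is smooth at the generic point of the image of $Y$. This image has codimension $\delta$, and the values $h(x)$ at the nodes are coordinates on its normal space.

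Let $K_0$ be the function field of the image of $Y$. Let $\widehat K\supset\C(Y)\supset K_0$ be the Galois extension obtained by ordering the lines and the nodes of the generic curve. For $g\in\mathrm{Gal}(\widehat K/K_0)$, let $\chi(g)$ be the sign of the permutation of the nodes. We call a form $\sigma$ of $\widehat K$ {\it alternating} if $g\sigma=\chi(g)\sigma$ for all $g$. The character $\chi$ corresponds to the local system $\pm{\bf R}$ of \cite{Va,Go}.

\begin{theorem}\label{key}
Assume (\ref{range}). There is a morphism of mixed Hodge structures
$$\rho:H^m(M_d)\to H^{m-\delta}(\widehat K)(-\delta)$$
such that the image of $\rho\otimes\C$ contains the class of every alternating $\dv\Psi$-admissible form of $\widehat K$.
\end{theorem}

{\it Proof.} Put $K=\C(\overline M)$, and let $v$ be the order of vanishing along the image of $Y$. Then $K(v)$ is the function field of the projectivized normal bundle. Over $\widehat K$ the normal space has coordinates $z_1,\ldots,z_\delta$, proportional to the values $h(x)$. The field $F=\widehat K(z_2/z_1,\ldots,z_\delta/z_1)$ is a Galois extension of $K(v)$ with the group $\mathrm{Gal}(\widehat K/K_0)$. We define $\rho$ as follows: take the residue at $v$, pull it back to $F$, and take the residues along $z_2=0,\ldots,z_\delta=0$.

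Let $\sigma$ be an alternating $\dv\Psi$-admissible form, and put
$$\tau=\dlog(z_2/z_1)\wedge\cdots\wedge\dlog(z_\delta/z_1).$$
The form $\sigma\wedge\tau$ does not change if the $z_j$ are multiplied by elements of $\widehat K^*$, and a permutation of the $z_j$ multiplies $\tau$ by its sign. So $\sigma\wedge\tau$ is Galois invariant, and it is a logarithmic form of $K(v)$.

Consider the divisors $B=c\dv U$ and $A=\dv\Delta-B$ on $\overline M$. The divisor $A$ is ample because $s>0$. By Proposition \ref{leading} we have $v(A)=0$ and $v(B)=\delta$. We claim that $\sigma\wedge\tau$ is $A$-admissible. By (b) this can be checked in $F$.

Let $w$ be a pole of $\sigma\wedge\tau$ in $F$. We apply (a) to $W\times\CP^{\delta-1}$, where $W$ is a model of $\widehat K$ on which the polar divisor of $\sigma$ has simple normal crossings. Since $w$ is monomial, it has two properties:
\begin{itemize}
\item $w|_{\widehat K}$ is either trivial or a positive multiple of a pole of $\sigma$;
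\item the value of $w$ on a polynomial in the $z_j/z_1$ with coefficients in $\widehat K$ is the minimum of its values on the terms.
\end{itemize}
Choose an invariant $J$ that does not vanish at the centre of $w$ in $\overline M$. Then $\Delta U^{-c}J^{-s/\deg J}$ is a local equation of $A$ there, and $\Psi J^{-s/\deg J}$ is a local equation of $\dv\Psi$ at the centre of $w$ in $Y$. So Proposition \ref{ratio} gives
$$w(A)=w(\dv\Psi)+\sum_{i}\sum_{x\in\ell_i}\frac{\theta_x}{b}\,w(\Phi_{i,x}/\Phi_i).$$
By the second property all terms of the double sum are nonnegative. If $w|_{\widehat K}$ is nontrivial, then $w(\dv\Psi)>0$, and so $w(A)>0$.

Suppose that $w|_{\widehat K}$ is trivial. Then $w(\dv\Psi)=0$, and $w$ is given by weights $w_x$ of the coordinates that are not all equal. By Lemma \ref{vertex},
$$w(\Phi_{i,x}/\Phi_i)=b\,\bigl(w_x-\min_{y\in\ell_i}w_y\bigr).$$
If all these numbers were zero, the weights would be constant along every line. Every node lies on a line and any two lines share a node, so all the weights would be equal. Hence again $w(A)>0$, and the claim is proved.

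By Theorem \ref{lift} there is a $\dv\Delta$-admissible form $\omega$ of $K$ with residue $\sigma\wedge\tau$ at $v$. It has no poles centred in $M_d$, so it is a holomorphic form of top degree on the orbifold $M_d$. It is closed, and it defines a class in $H^m(M_d)\otimes\C$. By (c), $\rho$ sends this class to a nonzero multiple of the class of $\sigma$. $\diamondsuit$

\subsection{Unions of lines}

Here we prove Theorem \ref{one}. Take $e=0$. Then $\Psi=T^{3/2}$, and $\widehat K$ is the function field of the space $X_d=Y\setminus\{T=0\}$ of $d$ ordered lines in general position. A transposition of two lines induces $d-2$ transpositions of the nodes, so $\chi=\sgn^d$.

Call a form {\it elementary} if it is a wedge product of logarithmic differentials of invertible functions on $X_d$. Such a form is $\dv\Psi$-admissible, because all its poles are centred in $\{T=0\}$. A nonzero integer combination of elementary forms spans a copy of $\Q(8-2d)$ in $H^{2d-8}(\widehat K)$, by (c). So Theorem \ref{one} follows from Theorem \ref{key}, the isomorphism (\ref{ps}) and the next proposition. (The cohomology of $X_5$ and $X_6$ is studied in \cite{DO}.)

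\begin{Prop}
For every $d\ge6$ there is an elementary form $\sigma$ on $X_d$ such that
\begin{equation}\label{sum}
\sum_{\pi\in S_d}\sgn(\pi)^d\,\pi\sigma\ne0.
\end{equation}
\end{Prop}

{\it Proof.} Let $\Omega$ be the product of the standard ${\cal O}(3)$-valued 2-forms on the $d$ planes, divided by the invariant volume form of $PGL_3$. It is $S_d$-invariant. Every form on $X_d$ is $\varphi\,\Omega$, where $\varphi$ is a rational invariant of degree $-3$ in each line.

In each case below, $\varphi$ is a ratio of products of brackets, with a squarefree denominator. We choose a set $\mathcal B$ of brackets, multiply (\ref{sum}) by their product, and restrict the coefficient of $\Omega$ to arrangements for which exactly these brackets vanish. The terms that survive are those whose denominators contain all of $\mathcal B$.

{\it Even $d$.} We use the cyclic form
$$\sigma_d=\frac{\Omega}{[123][234]\cdots[d-1,d,1][d,1,2]},$$
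which is familiar from the theory of the positive Grassmannian \cite{AH}. Up to a constant it is elementary. Indeed, $\sigma_4$ is a constant, and
$$\sigma_d\doteq\sigma_{d-1}\wedge\dlog(L_1/L_3)\wedge\dlog(L_2/L_3),$$
where $L_1,L_2,L_3$ are the three brackets of the denominator that contain $d$. This holds because their determinant as linear functions of $\ell_d$ is $\pm[d-2,d-1,1][d-1,1,2]$.

A cyclic shift preserves $\sigma_d$, and the reversal multiplies it by $(-1)^d$. So for even $d$, and also for $d=7$, the dihedral group acts on $\sigma_d$ by $\sgn^d$. In these cases (\ref{sum}) is $2d$ times a sum over the cyclic orders up to reversal.

For even $d$ take $\mathcal B=\{[123],[345],\ldots,[d-1,d,1]\}$. In a cyclic order, two triples of consecutive elements can have exactly one common element only if it is an end of both. So only the standard order survives, and the sum is nonzero.

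{\it The case $d=7$.} Take $\sigma_7$ and $\mathcal B=\{[123],[345],[567]\}$. Four orders survive; they are obtained from the standard one by the transpositions $(12)$ and $(67)$. Their contribution is
$$\Bigl(\frac1{[234][671]}-\frac1{[134][672]}\Bigr)\Bigl(\frac1{[456][712]}-\frac1{[457][612]}\Bigr).$$
When $[123]=[567]=0$, the numerators of the two factors are $[124][673]$ and $[467][512]$. These are nonzero.

{\it Odd $d\ge9$.} Label the lines by $0,\infty,1,\ldots,n$, where $n=d-2\ge7$. We can choose coordinates $(x_i,y_i)$ for the lines $1,\ldots,n$ so that, up to sign,
$$[0\,\infty\,i]=1,\qquad[0\,i\,j]=x_i-x_j,\qquad[\infty\,i\,j]=y_i-y_j.$$
The $x_i$ are defined up to a common affine transformation, and so are the $y_i$.

Let $\mathcal T$ be the path $1,2,\ldots,n$, and let $\mathcal T'$ be the tree obtained from it by replacing the edge $34$ with the edge $36$. Take the ratios of the differences $x_i-x_j$, $ij\in\mathcal T$, to one of them, and likewise for $y_i-y_j$, $ij\in\mathcal T'$. Let $\sigma$ be the wedge product of the logarithmic differentials of these $2n-4$ functions. Comparing divisors and degrees, we find
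$$\sigma\doteq\frac{\prod_i[0\,\infty\,i]^{k_i-3}}{\prod_{ij\in\mathcal T}[0\,i\,j]\prod_{ij\in\mathcal T'}[\infty\,i\,j]}\,\Omega,$$
where $k_i\ge2$ is the sum of the valencies of $i$ in the two trees. Let $\mathcal B$ consist of $[0,i,i+1]$ for odd $i<n$ and $[\infty,i,i+1]$ for even $i<n$. It defines the locus $x_1=x_2$, $y_2=y_3$, $x_3=x_4,\ldots$

Suppose that a permutation maps $\mathcal B$ into the denominator of $\sigma$. Each of the labels $0,\infty$ lies in at least three triples of $\mathcal B$ that pairwise have no other common element. A label $i\in\{1,\ldots,n\}$ lies in at most two such triples of the denominator, since every triple there contains $0$ or $\infty$. So the permutation preserves $\{0,\infty\}$, and it maps $\mathcal T$ to a Hamiltonian path in $\mathcal T\cup\mathcal T'$.

The only such path is $\mathcal T$, because $1$ and $n$ must be its ends. The edge $34$ is not in $\mathcal T'$, and this determines the action on $\{0,\infty\}$. So two terms survive: the identity, and the reversal of the path combined with the exchange of $0$ and $\infty$. On our locus the first term has a pole along $y_3=y_6$, and the second does not. Hence the sum is nonzero. $\diamondsuit$

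\subsection{A grid and a pencil}

Here we prove Theorem \ref{two}. We apply Theorem \ref{lift} once more, this time on $Y$, along a curve that lies in many components of the divisor $TN=0$.

Let $d$ and $e$ be as in Theorem \ref{two}. Then $e\ge4$ is even, and $k=d-3e-4$ lies between $0$ and $5$. Put $p(x)=x(x-1)\cdots(x-e+1)$, and consider the pencil of curves
$$C_t:\quad p(x)=t\,p(y).$$
Its base locus is the grid $\{0,\ldots,e-1\}^2$. Denote by $D_j$ the line $x-y=j$ and by $D_j'$ the line $x+y=e-1+j$. The reflection $y\mapsto e-1-y$ preserves every $C_t$ and exchanges $D_j$ with $D_j'$.

Let $\ell_1,\ldots,\ell_r$ be the following $r=2e+4+k=d-e$ lines:
\begin{itemize}
\item the lines $x=i$ and $y=i$ for $0\le i\le e-1$;
\item the lines $D_0$, $D_1$, $D_3$, $D'_{-1}$;
\item $D_{-1}$ if $k$ is odd; $D_2$ and $D'_2$ if $k\ge2$; $D_{-2}$ and $D'_{-2}$ if $k\ge4$.
\end{itemize}

\begin{lemma}\label{pencil}
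For general $t$, none of $R$, $S$, $\Delta(C)$, $U(C)$ vanishes at $(\ell_1,\ldots,\ell_r,C_t)$. As a function of $t$, the invariant $R$ is a square times a quartic polynomial with distinct roots.
\end{lemma}

{\it Proof.} The base points are simple. By Bertini's theorem a general $C_t$ is nonsingular and transversal to all the $\ell_i$. We must show that it has no undulation points and no flexes on the $\ell_i$. We first exclude flexes at three kinds of special points.

A base point $(i,j)$ is a flex if $tp''(i)p'(j)^2=p''(j)p'(i)^2$. This holds for only one $t$, since $p''(i)/2p'(i)=\sum_{l\ne i}1/(i-l)\ne0$ for even $e$. At a nonsingular point where $p'(x)p'(y)=0$ the tangent has contact of order 2, because $p'$ has simple roots. For the points at infinity, move the origin to the centre of the grid, so that $p=x^e-\kappa x^{e-2}+\cdots$ with $\kappa\ne0$. The tangents at infinity are $y=\lambda x$ with $t\lambda^e=1$. They have contact of order 2 unless $\lambda^2=1$, which forces $t=1$.

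Away from these points the curves $C_t$ are the trajectories of the vector field $\xi=u(x)\partial_x+u(y)\partial_y$, where $u=p/p'$. The flexes are the zeros of $G=u'(x)-u'(y)$, and the undulation points are given by $G=\xi G=0$. The function $G$ has finitely many critical points. So a curve on which $G=\xi G=0$ is tangent to $\xi$, and it lies in a single $C_t$. Hence a general $C_t$ has no undulation points.

Suppose that $G$ vanishes identically on a line. Since $u'$ is not constant, the line is the graph of an invertible affine map. This map preserves the set of poles of $u'$, that is, the roots of $p'$, which are real. So the line is $D_0$ or $D_0'$. Both are contained in $C_1$, and they meet the other members of the pencil only at base points. This proves the first statement.

For the lines of the grid and for $D_0$, the discriminant $\Disc_\ell(C_t)$ is an even power of a linear function of $t$ or a constant. For $j\neq 0$ the pencil cuts out on $D_j$ and on $D_j'$ some fixed points and $|j|$ moving points. Modulo squares only the discriminant of the moving part matters. So $D_{\pm1}$ and $D'_{-1}$ contribute squares. By symmetry, so does each pair $D_j,D_j'$.

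There remains $D_3$, on which the moving points are given by
\begin{equation}\label{cubic}
t=\frac{x(x-1)(x-2)}{(x-e)(x-e-1)(x-e-2)}.
\end{equation}
By Rolle's theorem this function has a critical point in each of the intervals $(0,1)$, $(1,2)$, $(e,e+1)$, $(e+1,e+2)$. Since its degree is 3, these are all its critical points, they are simple, and their values are distinct. $\diamondsuit$
\medskip

For general $t$ all points of the curve $\ell_1\cdots\ell_rC_t$ have multiplicity less than $d/3$. Indeed, the multiplicity is at most 5 in the affine plane, and at most $\max(e,3+\lceil k/2\rceil)$ at infinity. By the Hilbert--Mumford criterion the curve is stable. So the points $(\ell_1,\ldots,\ell_r,C_t)$ define a rational curve $Z\subset Y$, and $Y$ is smooth at its generic point.

\begin{lemma}\label{rigid}
\begin{enumerate}
\item Every first order deformation of $(\ell_1,\ldots,\ell_r)$ that preserves all concurrent triples comes from $PGL_3$.
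\item The curves $\pi Z$, $\pi\in S_r$, are distinct.
\end{enumerate}
\end{lemma}

{\it Proof.} 1. We work over $\C[\eps]/(\eps^2)$. The vertical lines stay concurrent, and so do the horizontal ones. Using $PGL_3$, we fix their two common points and the vertices $(0,0)$ and $(1,1)$. The line $D_0$ then shows that the lines of the grid are $x=a_i$ and $y=a_i$, where $a_0=0$ and $a_1=1$.

The line $D_1$ gives $a_{i+1}=(1+\eps\mu)a_i+1$ for some $\mu$, so $a_i=i+\eps\mu\binom i2$. The line $D'_{-1}$ shows that $a_i+a_{e-2-i}$ is an affine function of $i=0,\ldots,e-2$. Hence $\mu=0$. Each remaining line passes through two points that are now fixed: either two points of the grid or, for $D_3$, the points $(3,0)$ and $D_0\cap D_1$.

2. If $\pi Z=Z$, then $\pi$ is induced by a projective transformation that preserves the pencil, and hence the grid. Consider the lines that contain $e$ points of the grid. Outside the grid, only the common points of the vertical and of the horizontal lines lie on three of them. So the transformation is a symmetry of the square.

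It must preserve $D_3$, which is the only one of the lines $D_{\pm3},D'_{\pm3}$ in our list. So it is the identity or the reflection in $D_0'$. This reflection maps $D'_{-1}$ to $D'_1$, which is not in the list. $\diamondsuit$
\medskip

Let $\mathcal N$ be the normal space of $Z$ at its generic point. Its dimension over $\C(Z)$ is $q=m-\delta-1$. A vector of $\mathcal N$ is a pair $(\dot\ell,\dot C)$, where $\dot\ell$ is taken modulo $PGL_3$ and $\dot C$ modulo $\langle p(x),p(y)\rangle$. Each factor of $TN$ that vanishes on $Z$ has a nonzero differential, which is a linear function on $\mathcal N$. In particular, each point of the grid gives such a function, and for $\dot\ell=0$ it is the value of $\dot C$ at this point.

By Lemma \ref{rigid} we can fix $2r-8$ brackets whose differentials define the subspace $\dot\ell=0$. For each $j=1,\ldots,e-1$ choose a subset $\Gamma_j\subset\{0,\ldots,e-1\}$ that has $e-j+1$ elements and contains $0$. Put $\Gamma_0=\{0,\ldots,e-1\}$. The number of possible collections $\Gamma=(\Gamma_j)$ is
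$$\prod_{j=1}^{e-1}\binom{e-1}{e-j}=\prod_{j=0}^{e-1}\binom{e-1}{j}.$$
Given $\Gamma$, let $y_1,\ldots,y_q$ be the differentials of the fixed brackets together with the functions given by the points $(i,j)$, $i\in\Gamma_j$. Put
$$\tau_\Gamma=\dlog(y_2/y_1)\wedge\cdots\wedge\dlog(y_q/y_1).$$
The next lemma is a special case of the broken circuit construction for arrangements \cite{OT}.

\begin{lemma}\label{indep}
For each $\Gamma$ the functions $y_1,\ldots,y_q$ form a basis of $\mathcal N^*$. The forms $\tau_\Gamma$ on ${\bf P}(\mathcal N)$ are linearly independent over $\C(Z)$.
\end{lemma}

{\it Proof.} Every vector with $\dot\ell=0$ can be written uniquely as
$$\dot C=\sum_{j=0}^{e-1}F_j(x)\,y(y-1)\cdots(y-j+1),\qquad\deg F_j<|\Gamma_j|.$$
Its value at $(i,j)$ is $j!\,F_j(i)$ plus terms that involve $F_0,\ldots,F_{j-1}$. This gives the first statement.

The form $\tau_\Gamma$ is a nonzero multiple of the standard volume form divided by $y_1\cdots y_q$. Take a linear relation between the $\tau_\Gamma$, multiply it by the differentials of the fixed brackets, and restrict it to $\dot\ell=0$. Then replace $F_j$ by $\eps_jF_j$, where $\eps_0\ll\eps_1\ll\cdots$, and take the leading term. We obtain a relation, with the same coefficients up to nonzero factors, between the functions $\prod_j\prod_{i\in\Gamma_j}F_j(i)^{-1}$.

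So it suffices to show that for fixed $j\ge1$ the functions $F\mapsto\prod_{i\notin\Gamma_j}F(i)$ are independent. At $F=\prod_{i\in\Gamma_j\setminus\{0\}}(x-i)$ the function corresponding to $\Gamma_j$ is nonzero, and all the others vanish. $\diamondsuit$
\medskip

{\it Proof of Theorem \ref{two}.} The restriction of $\chi$ to $\mathrm{Gal}(\widehat K/\C(Y))$ corresponds to the extension $K'=\C(Y)(\sqrt R)$. This field is Galois over $K_0$. By Lemma \ref{pencil} the double cover is unramified at the generic point of $Z$, and the preimage of $Z$ is birational to an elliptic curve $\mathcal E$. Explicitly, $\mathcal E$ is the double cover of $\CP^1$ branched at the critical values of (\ref{cubic}). Let $\alpha\ne0$ be a holomorphic 1-form on $\mathcal E$.

The order of vanishing along $Z$ extends to a unique divisor $v$ of $K'$, and $K'(v)$ is the function field of ${\bf P}(\mathcal N)$ over $\C(\mathcal E)$. Denote by $v_\pi$ the analogous divisor for $\pi Z$. By Lemma \ref{rigid} these divisors are distinct.

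Choose $\eta\ge0$ so that $\Psi_0=(TN)^a\Delta(C)^\eta$ has the same degree $s_0$ in $C$ and in each line. This is possible because the degree of $TN$ in a line, $(r-1)(d+e-2)/2$, exceeds its degree in $C$. Since $(r-1)(d+e-2)=d(d-3)-(e-2)(e+1)$, we have
$$s_0<\tfrac34\,d(d-3e-3)<s.$$
By Lemma \ref{pencil}, the divisors $\dv\Psi$ and $\dv\Psi_0$ coincide near the generic point of each $\pi Z$. Let $\nu>0$ be their common multiplicity there.

Let $J$ be a general section of a high power of the ample bundle on $Y$ that vanishes on all the curves $\pi Z$. Then $v_\pi(\dv J)=1$ for all $\pi$, and the differential of $J$ along $Z$ has nonzero coefficients in each of the bases of Lemma \ref{indep}. Put
$$B=(1-\eps)\dv\Psi_0+\eps\nu\dv J,\qquad A=\dv\Psi-B.$$
Since $s_0<s$, the divisor $A$ is ample for small rational $\eps>0$. We have $v_\pi(A)=0$ and $v_\pi(B)=\nu$.

The form $\alpha\wedge\tau_\Gamma$ of $K'(v)$ is $A$-admissible. To see this, apply (a) to the model $\mathcal E\times\CP^{q-1}$ with the homogeneous coordinates $y_i$. Since $\alpha$ is holomorphic, a pole $w$ is trivial on $\C(\mathcal E)$, and its centre is a proper coordinate subspace of ${\bf P}(\mathcal N)$. Near the generic point of $Z$ we have $A=\eps(a\dv(TN)-\nu\dv J)$. The centre of $w$ lies in one of the hyperplanes defined by the factors of $TN$, and it does not lie in the hyperplane defined by $J$. So $w(A)>0$.

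By Theorem \ref{lift} there is a $\dv\Psi$-admissible form $\sigma'$ of $K'$ whose residue is $\alpha\wedge\tau_\Gamma$ at $v$ and zero at the other $v_\pi$. Put
$$\sigma_\Gamma=\frac12\sum_{g\in\mathrm{Gal}(K'/K_0)}\chi(g)\,g\sigma'.$$
This form is alternating and $\dv\Psi$-admissible. The stabilizer of $v$ is generated by the involution of $K'$ over $\C(Y)$, which has $\chi=-1$, changes the sign of $\alpha$ and preserves $\tau_\Gamma$. So the residue of $\sigma_\Gamma$ at $v$ is again $\alpha\wedge\tau_\Gamma$.

Now compose the map $\rho$ of Theorem \ref{key} with the trace from $\widehat K$ to $K'$ and with the residue at $v$. We obtain a morphism
$$\rho':H^m(M_d)\to H^q(K'(v))(q-m)$$
whose complexified image contains the classes of all the forms $\alpha\wedge\tau_\Gamma$. The cup products with the rational classes $\tau_\Gamma/(2\pi i)^{q-1}$ define a morphism
$$\iota:\bigoplus_\Gamma H^1(\mathcal E)(1-m)\to H^q(K'(v))(q-m).$$
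By Lemma \ref{indep} and (c), $\iota$ is injective on the part of type $(m,m-1)$. Its kernel is a Hodge substructure, so $\iota$ is injective. The image of $\rho'\otimes\C$ contains the image of this part and is stable under complex conjugation. Hence the image of $\rho'$ contains the image of $\iota$. $\diamondsuit$

\subsection{Betti numbers and points over finite fields}

{\it Proof of Corollary \ref{growth}.} By Stirling's formula the logarithm of the product in Theorem \ref{two} is $e^2/2-O(e\log e)$, and $e=d/3-O(1)$. This gives the lower bound.

For the upper bound put $n=\dim\Pi_d$ and $D=\deg\Delta$. Let $\mathcal G\subset\Pi_d\times\Pi_d^*$ be the graph of $\dlog\Delta$. By \cite[Theorem 1]{DP}, the complement of a hypersurface $F=0$ in $\CP^k$ is obtained, up to homotopy, from its general hyperplane section by attaching $\deg(\mathrm{grad}\,F)$ cells of dimension $k$. We apply this to the restrictions of $\Delta$ to the members $\Lambda$ of a general flag in $\Pi_d$. The degree of the gradient is the number of $f\in\Lambda$ at which $\dlog\Delta|_\Lambda$ equals a given general covector, so it is at most $\deg\mathcal G$. Thus the total Betti number of $P_d/\C^*$ is at most $n\deg\mathcal G$. By (\ref{ps}) the same is true for $M_d$. It remains to show that $\deg\mathcal G\le\exp(57d^2)$.

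Fix $f_0\in P_d$. For general $f$ the polynomial $\Delta(f-uf_0)$ has distinct roots $u_1,\ldots,u_D$, and the curve $f-u_jf_0$ has a single node $p_j$. Then $\Delta(f)=\Delta(f_0)\prod u_j$, and $\dlog u_j$ is the covector $\xi_j:h\mapsto h(p_j)/f(p_j)$. The points $(f,\xi_1,\ldots,\xi_D)$, for all orderings of the roots, form a variety $\widetilde{\mathcal G}$ of dimension $n$. The linear map $(f,(\xi_j))\mapsto(f,\sum\xi_j)$ has degree $D!$ from $\widetilde{\mathcal G}$ to $\mathcal G$. So some affine subspace of codimension $n$ meets $\widetilde{\mathcal G}$ in $D!\deg\mathcal G$ isolated points.

Complete each of the $D+1$ factors to a projective space. The class of the closure of an affine subspace is a sum of distinct monomials in the hyperplane classes, since a linear system has at most one isolated solution. By \cite[\S 12.2]{Fu},
$$D!\deg\mathcal G\le\sum_{k_0+\cdots+k_D=n}\mu(k_0,\ldots,k_D).$$
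Here $\mu$ is the number of points of $\widetilde{\mathcal G}$ that satisfy $k_0$ general affine equations on $f$ and $k_j$ general affine equations on each $\xi_j$.

The covector $\xi_j$ lies in a cone of dimension 3, so we may assume that $k_j\le3$ for $j\ge1$. Suppose that $l$ of these $k_j$ are positive. For each such $j$, the pair $(p_j,u_j)\in\CP^2\times\C$ satisfies the three equations $\nabla f(p_j)=u_j\nabla f_0(p_j)$ and $k_j$ equations of the form $f(p_j)=h(p_j)$. The solutions that come from $\widetilde{\mathcal G}$ are isolated, because $(p_j,u_j)$ is locally determined by $f$. The other roots can be ordered in $(D-l)!$ ways. So the multihomogeneous B\'ezout theorem gives
$$\mu(k_0,\ldots,k_D)\le(D-l)!\prod_{j\ge1,\ k_j>0}3\binom{k_j+2}{2}d^2.$$
Since $3(3+6+10)=57$, we obtain
$$\deg\mathcal G\le\sum_l\binom Dl\frac{(D-l)!}{D!}(57d^2)^l\le\exp(57d^2).\qquad\diamondsuit$$

{\it Proof of Corollary \ref{count}.} Suppose that the count is polynomial. By Katz's theorem \cite{Ka}, the Hodge--Deligne polynomial of $P_d$ is then a polynomial in $uv$. By Poincar\'e duality and (\ref{ps}), the same holds for
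$$\sum_{i,j,k}(-1)^i\,h^{j,k}(H^i(M_d))\,u^jv^k.$$
The type $(m,m-1)$ cannot occur in $H^i$ for $i<m$ \cite{De}, and $H^i(M_d)=0$ for $i>m$. So the coefficient of $u^mv^{m-1}$ is $\pm h^{m,m-1}(H^m(M_d))$. By Theorem \ref{two} it is nonzero, which is a contradiction. $\diamondsuit$

\end{document}
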